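# Hurwitz spaces are unirational in degree six and eventually of general type in every higher degree

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the Hurwitz space of degree six covers of the line is unirational in every genus, and that for $d\ge7$ the Hurwitz space of degree $d$ covers is of general type in genus $g\ge10d^3$. This determines the Kodaira dimension of the locus of $d$-gonal curves for every $d$ and all large $g$.

## 1. Introduction

We work over $\mathbb C$. Let $\mathcal H_{d,g}$ be the moduli space of connected, simply branched, degree $d$ covers of $\mathbb P^1$ of genus $g$, up to isomorphism of source and target. The $b=2g+2d-2$ branch points are unordered. The space is irreducible of dimension $b-3$.

**Previous results.**

- $\mathcal H_{d,g}$ is unirational for $d\le5$ (Petri, B. Segre, Arbarello–Cornalba [AC]).
- Geiß [Ge] proved that $\mathcal H_{6,g}$ is unirational for $5\le g\le28$ and for $g=30,31,33,35,36,40,45$. Only finitely many unirational cases with $d\ge6$ and $g\ge10$ were known; see [ST, §1].
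- Results in the opposite direction need $d$ to be about $g/2$ or larger [HM, Fa, Mu], or need the branch points to be ordered [FM].

To my knowledge, there was no $d\ge6$ for which the Kodaira dimension was known for infinitely many $g$. Schreyer and Tanturri [ST, Questions 1–3] asked whether there are only finitely many unirational cases with $d\ge6$ and $g\ge10$, and in particular whether this holds for $d=6$ and for $d=7$. We show that the answers are no, no and yes.

**Theorem A.** *$\mathcal H_{6,g}$ is unirational for every $g$.*

**Theorem B.** *If $d\ge7$ and $g\ge10d^3$, then $\mathcal H_{d,g}$ is of general type.*

For $g>(d-1)^2$, the Castelnuovo–Severi inequality shows that $\mathcal H_{d,g}$ is birational to the $d$-gonal locus in $\mathcal M_g$. So for large $g$ that locus is unirational if $d\le6$ and of general type if $d\ge7$. The bound $10d^3$ is not claimed to be optimal.

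**Method.** Theorem B follows the strategy that Schwarz [Sch, Chapter 4] used for pointed hyperelliptic curves, building on [HM]. One reads off the canonical class from the branch map to $\overline M_{0,b}/S_b$, cancels its negative part with a divisor defined by the covering curve, and controls the singularities by ages.

Our divisor classes come from irreducible representations of $S_d$. The associated bundles on $\mathbb P^1$ are studied in [CVZ, LL], and their discriminants generalise the Maroni and syzygy divisor classes of [Pa, DP]. The new points are that two-row representations give the required signs, and that the bundles need only be nearly balanced.

Theorem A is proved by induction on the genus, starting from Geiß's cases. It uses surfaces cut out by three relative quadrics, which generalise the K3 surfaces of Mori and Mukai [MM]. Section 2 is independent of the later sections.

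## 2. Degree six

Put $n=g+5$. Let $\mathrm{Hur}_n$ be the variety of simply branched sextic covers $f:\Gamma\to\mathbb P^1$ of genus $g$ with the target fixed. It is irreducible of dimension $2n$, carries a universal family, and dominates $\mathcal H_{6,g}$. Smooth covers of genus $g$ that are not simply branched depend on fewer than $2n$ parameters.

We use three known results.

1. [CE, Theorem 2.1] Let $f$ be a sextic cover with $\Gamma$ integral and Gorenstein of arithmetic genus $g$. The bundle $E=\ker(\mathrm{tr}:f_*\omega_f\to\mathcal O)$ has rank $5$ and degree $n$. It gives the *relative canonical embedding* of $\Gamma$ in $\pi:\mathbb P=\operatorname{Proj}\operatorname{Sym}E\to\mathbb P^1$, and the tautological class $H$ restricts to $\omega_f$. The bundle $F=\pi_*I_\Gamma(2H)$ has rank $9$ and degree $3n$. Its fibre $F_t$ is the space of quadrics through $\Gamma_t\subset\mathbb P^4$, and these generate the ideal of $\Gamma_t$. If $\Gamma_t$ is reduced, no five of its points lie in a hyperplane.
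2. [BP, Main Theorem] If $g\ge15$ and $f$ is general, the degrees of the summands of $F$ differ by at most one.
3. [Ge, §4] For $10\le n\le33$, a unirational family of curves in $\mathbb P^1\times\mathbb P^2$ dominates $\mathcal H_{6,g}$ via the first projection. Composing with $\mathrm{PGL}_2$ shows that $\mathrm{Hur}_n$ is unirational.

### 2.1 A surface containing the curve

Let $n=3k+a\ge24$ with $a\in\{0,1\}$, and let $f$ be general. Then
$$F=\mathcal O(k+1)^{3a}\oplus\mathcal O(k)^{9-3a}.$$
Write $C$ for the class of a fibre of $\pi$, and put $Q=2H-kC$. The space $A=H^0(I_\Gamma(Q))$ has dimension $9+3a$ and generates $I_\Gamma(Q)$.

Let $S$ be the zero scheme of a general three-dimensional subspace $W\subset A$. It is a smooth surface. Away from $\Gamma$ this is Bertini's theorem. Along $\Gamma$ it holds because three general sections of the globally generated rank four bundle $N_\Gamma^\vee(Q)$ on a curve are everywhere independent.

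The Koszul resolution and adjunction give
$$\pi_*\mathcal O_S=\mathcal O,\qquad R^1\pi_*\mathcal O_S=E^\vee(-a),\qquad R\pi_*I_S(Q)=\mathcal O^3,\qquad \omega_{S/\mathbb P^1}=\mathcal O_S(H+aC).\tag{1}$$
Thus $S$ is connected, its fibres $C_t$ are canonical curves of genus $5$, and $\mathcal O_\Gamma(\Gamma)=f^*\mathcal O(-a)$.

We have $H^0(E^\vee(1))=0$. Otherwise $h^0(f^*\mathcal O(1))\ge3$, and since $f$ has primitive monodromy, $\Gamma$ would be birational to a plane sextic, whereas $g>10$. Hence $H^1(\mathcal O_S(mC))=0$ for $m=0,1$. Now consider
$$0\to\mathcal O_S(mC)\to\mathcal O_S(\Gamma+mC)\to f^*\mathcal O(m-a)\to0 .$$
These sequences show that $\dim|\Gamma|=1-a$, that $\dim|\Gamma+C|=3-a$, and that $|\Gamma+aC|$ has a member disjoint from $\Gamma$.

We therefore get a morphism $\alpha:S\to\mathbb F_a$ over $\mathbb P^1$ to the Hirzebruch surface, generically finite of degree six. It satisfies $\Gamma=\alpha^*\sigma$ for a section $\sigma$ with $\sigma^2=-a$. If $\mathfrak f$ is a ruling, then $|\Gamma+C|=\alpha^*|\sigma+\mathfrak f|$.

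Suppose that $D\in|\sigma+\mathfrak f|$ is smooth and that $\Gamma'=\alpha^*D$ is integral. Then $f':\Gamma'\to\mathbb P^1$ is a sextic cover of arithmetic genus $g+10$.

**Lemma 2.1.** *The triples $(f,W,D)$ that give a fixed cover $f'$ form a family of dimension at most $1+8a$.*

*Proof.* Since $D^2=2-a$, we have $\omega_{f'}=\mathcal O_{\Gamma'}(H+2C)$. This gives a map $E(2)\to f'_*\omega_{f'}$. On a general fibre it sends $\omega\in H^0(\omega_{C_t})$ to the residues of $z\omega$, where $z$ has polar divisor $\Gamma'_t$.

By the residue theorem, the image has trace zero. The map is injective because $\Gamma'_t\sim\Gamma_t$ lies in no canonical divisor. Both $E(2)$ and the trace-zero bundle of $f'$ have rank $5$ and degree $n+10$, so they coincide. Thus $\Gamma'\subset\mathbb P$ is the relative canonical embedding of $f'$. In particular, $f'$ determines $\mathbb P$ and $Q$.

By (1),
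$$h^0(I_{\Gamma'}(Q))=3+h^0(S,Q-C-\Gamma)=3+h^0(F(-k-1))=3+3a.$$
So $W\subset H^0(I_{\Gamma'}(Q))$ varies in a Grassmannian of dimension $9a$. Given $W$, the curve $\Gamma$ varies in $|\Gamma'-C|$, which has dimension $1-a$. ∎

**Proposition 2.2.** *Let $n\ge24$ with $n\equiv0$ or $1\pmod3$. If $\mathrm{Hur}_n$ is unirational, so is $\mathrm{Hur}_{n+10}$.*

*Proof.* The system $|\Gamma+C|$ is base point free with positive self-intersection, so its general member is smooth and connected. The triples $(f,W,D)$ form a unirational variety. By Lemma 2.1, the covers $f'$ depend on at least
$$2n+3(6+3a)+(3-a)-(1+8a)=2(n+10)$$
parameters. ∎

### 2.2 Imposing a node

To reach multiples of three we make $D$ tangent to the branch curve of $\alpha$. The next lemma lets us do this unirationally.

**Lemma 2.3.** *Let $K\supset\mathbb C$ be a field. Let $\Lambda\subset\mathbb P^4_K$ consist geometrically of six distinct points, no five in a hyperplane. Consider pairs $(C,p)$, where $C\supset\Lambda$ is a smooth complete intersection of three quadrics and $p$ is a ramification point of the pencil $|\Lambda|$ on $C$. The variety of these pairs is irreducible and $K$-unirational.*

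*Proof.* By Riemann–Roch, $|\Lambda|$ is a base point free pencil. Let $A_\Lambda$ be the nine-dimensional space of quadrics through $\Lambda$. Let $\mathcal Y$ be the variety of triples $(\xi,q_1,q_2)$ such that:

- $\xi\subset\mathbb P^4\setminus\Lambda$ is a nonreduced scheme of length two;
- $q_1,q_2\in A_\Lambda$ vanish on $\xi$;
- $Y=V(q_1,q_2)$ is a smooth surface that does not contain the line spanned by $\xi$.

Since $\omega_Y=\mathcal O_Y(-1)$, the space $\operatorname{Ext}^1_Y(I_\Lambda(2),\mathcal O_Y)=H^1(I_\Lambda(1))^\vee$ is one-dimensional. The nonsplit extension
$$0\to\mathcal O_Y\xrightarrow{\theta_0}\mathcal G\to I_\Lambda(2)\to0$$
is locally free by the Cayley–Bacharach criterion, and $h^0(\mathcal G)=8$. The connecting map $H^1(I_\Lambda(1))\to H^2(\mathcal O_Y(-1))$ is an isomorphism, so $H^1(\mathcal G(-1))=0$. Also $H^2(\mathcal G(-2))=H^0(\mathcal G(-1))^\vee=0$.

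A general plane containing $\xi$ meets $Y$ in a finite scheme. The Koszul resolution of that scheme shows that $H^0(\mathcal G)\to H^0(\mathcal G|_\xi)$ is surjective. This has two consequences.

First, $\xi$ imposes two conditions on $A_\Lambda$. So $\mathcal Y$ is open in a vector bundle over an open subset of the projectivised tangent bundle of $\mathbb P^4$.

Second, $h^0(\mathcal G\otimes I_\xi)=4$, and this space does not contain $\theta_0$. So the quadrics $q_3\in A_\Lambda$ whose restriction to $Y$ lifts to $H^0(\mathcal G\otimes I_\xi)$ form a rank six vector bundle $\mathcal Y'$ over $\mathcal Y$. Its total space is $K$-rational.

Suppose $q_3\in A_\Lambda$ cuts a smooth curve $C$ on $Y$, and lift it to $\theta\in H^0(\mathcal G)$. Then $q_3=\theta_0\wedge\theta$, so $\theta|_C=z\theta_0$ with $z\in H^0(\mathcal O_C(\Lambda))$. The function $z$ is nonconstant because $H^0(\mathcal G(-2))=0$. Some lift $\theta-c\theta_0$ vanishes on $\xi$ exactly when $\xi\subset C$ and $z|_\xi$ is constant, that is, when $\xi=2p$ for a ramification point $p$.

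Hence an open subset of $\mathcal Y'$ maps to the variety of pairs. The map is surjective, since two general quadrics through $C$ cut out a smooth surface that does not contain the tangent line at $p$. ∎

**Proposition 2.4.** *Let $n\ge24$ with $3\mid n$. If $\mathrm{Hur}_n$ is unirational, so is $\mathrm{Hur}_{n+9}$.*

*Proof.* Here $a=0$. Evaluation $A\to F_t$ is an isomorphism for every $t$, and $\alpha=(t,s)$ maps $S$ to the quadric $\mathbb P^1\times\mathbb P^1\subset\mathbb P^3$.

Let $\mathcal R$ parametrise $(f,t,W,p)$, where $\Gamma_t$ is reduced, $C_t$ is smooth, and $p$ is a ramification point of $s|_{C_t}$. It is finite and flat over an open set of triples $(f,t,W)$. By Lemma 2.3 over the function field of $\mathrm{Hur}_n\times\mathbb P^1$, it is irreducible and unirational.

We claim that at a general point of $\mathcal R$, the fibre of $\alpha$ through $p$ has five points, and the component $B$ of the branch curve through $\alpha(p)$ is not a line. By irreducibility it suffices to check this near a ramification point $p_0\in\Gamma_{t_0}$ of $f$, for general $(f,W)$. The fibre of $\alpha$ through $p_0$ is $\Gamma_{t_0}$, which has five points. Since $F_{t_0}$ cuts out the curvilinear scheme $\Gamma_{t_0}$, the curve $C_{t_0}$ is smooth at $p_0$. In local coordinates $(s,w)$ with $\Gamma=\{s=0\}$, we thus have
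$$t-t_0=cs+w^2+O(sw,s^2),\qquad c\ne0.$$
So neither $s$ nor $t$ is constant on the branch curve. This proves the claim.

Let $D$ be cut out by a general plane containing the tangent line to $B$ at $\alpha(p)$. This plane is a general point of the dual surface of $B$. By biduality, $D$ is smooth, is simply tangent to the branch curve at $\alpha(p)$, and is transverse to it elsewhere. It also avoids the images of curves contracted by $\alpha$. Therefore $\Gamma'=\alpha^*D$ has exactly one singularity, a node.

The curve $\Gamma'$ is connected, being nef and big. If it were reducible, its two components would have degrees $i$ and $6-i$ over $D$ and would meet once. Their self-intersections would be $2i-1$ and $11-2i$, contradicting the Hodge index theorem. So $\Gamma'$ is integral of geometric genus $g+9$.

These triples $(f,W,D)$ form a unirational family of dimension $2n+18+2$. By Lemma 2.1, the nodal covers depend on at least $2n+19$ parameters. A nodal cover is recovered from its normalisation by identifying two points of a fibre, which is a one-parameter choice. So the normalisations depend on at least $2(n+9)$ parameters. ∎

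**Proof of Theorem A.** The cases $g\le4$ are classical (see [ST, §1]), and Geiß's theorem covers $10\le n\le33$. Let $n\ge34$. If $3\nmid n$, apply Proposition 2.2 to $n-10$. If $3\mid n$, apply Proposition 2.4 to $n-9$. The theorem follows by induction. ∎

## 3. Bundles attached to representations

From now on $d\ge4$, $G=S_d$ and $n=b/2=g+d-1$. Let $V$ be an irreducible representation of $G$ of dimension $r\ge2$. Let $\chi_2,\chi_3,\chi_{22}$ be its character values on $(12)$, $(123)$ and $(12)(34)$, divided by $r$. Put
$$p=\frac{1-\chi_2}2,\qquad x_V=\frac{1-\chi_3}{1-\chi_2^2},\qquad y_V=\frac{1-\chi_{22}}{1-\chi_2^2}.$$
Squaring the sum of all transpositions in the group algebra gives
$$2(d-2)\,x_V+\tbinom{d-2}2\,y_V=\tbinom d2.\tag{2}$$

By Frobenius' formula, $\binom d2\chi_2$ is the sum of the contents of the Young diagram. Hence every nontrivial irreducible representation has $\chi_2\le1-\frac2{d-1}$. This is the spectral gap of random transpositions [DS]. Applying it to $V$ and to $V\otimes\mathrm{sgn}$ gives $p,\,1-p\ge\frac1{d-1}$.

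For a transposition $\tau$, let $P_\tau=(1-\tau)/2$. Define
$$\Psi(f)=pf+\frac{f(1-f)}{2(d-1)}.$$
Then $0\le\Psi'\le1$ on $[0,1]$.

**Lemma 3.1.** *If $F\subset V$ is a subspace of dimension $rf$, then $\dim P_\tau F\ge r\Psi(f)$ for some transposition $\tau$.*

*Proof.* Take $V$ unitary, and let $\Pi$ be the orthogonal projection onto $F$. The operator $M=\Pi P_\tau\Pi$ has eigenvalues in $[0,1]$, so
$$\dim P_\tau F=\operatorname{rk}M\ge\operatorname{tr}M+\operatorname{tr}(M-M^2).$$
By Schur's lemma, the average of $\operatorname{tr}M$ over $\tau$ is $rpf$.

Put $\Pi_0=\Pi-f\cdot\mathrm{id}$. In the Hilbert–Schmidt norm, $\|\Pi_0\|^2=rf(1-f)$ and
$$\operatorname{tr}(M-M^2)=\tfrac14\big(\|\Pi_0\|^2-\langle\Pi_0,\tau\Pi_0\tau\rangle\big).$$
The traceless endomorphisms of $V$ contain no invariants. By the spectral gap, the average of this expression is at least $rf(1-f)/(2d-2)$. ∎

Let $\varphi:\widetilde\Gamma\to\mathbb P^1$ be the Galois closure of a simply branched cover, and set
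$$E_V=(V\otimes\varphi_*\mathcal O)^G=\bigoplus_{i=1}^r\mathcal O(a_i),\qquad a_1\ge\dots\ge a_r.$$
The subsheaf $\varphi^*E_V\subset V\otimes\mathcal O$ consists of the sections whose value at each ramification point is fixed by the stabiliser of that point. There are $n|G|$ ramification points. So $-n\le a_i\le0$, and the $a_i$ have mean $-np$. Write $z_+=\max(z,0)$.

**Proposition 3.2.** *For a general cover,* $\ \frac1r\sum_i(a_i+np)_+\le\frac52(d-1)p(1-p)$.

*Proof.* For a general cover with $2n$ branch points, put $u_n(m)=\frac1r\sum(a_i+m)_+$. For integers $m$ this equals $h^0(E_V(m-1))/r$. We first show that for such $m$,
$$u_{n+1}(m)\le u_n(m)-\Psi\big(u_n(m)-u_n(m-1)\big).\tag{3}$$

Take a disc with coordinate $z$ that contains no branch point. Over it, replace the trivial $G$-cover by the cover induced from $w^2=z^2-\epsilon$ along $\langle\tau\rangle\subset G$. Glue near the boundary using the branch $w\approx z$. For small $\epsilon\ne0$ the new cover has $2n+2$ branch points.

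Over the disc, the new bundle is $(V^\tau\otimes\mathcal O)\oplus(P_\tau V\otimes w\mathcal O)$. So these bundles specialise at $\epsilon=0$ to $\{s\in E_V:P_\tau s(0)=0\}$. The image of $H^0(E_V(m-1))$ in the fibre at $z=0$ has dimension $r(u_n(m)-u_n(m-1))$. Lemma 3.1 and semicontinuity now give (3).

Put $A=(d-1)p(1-p)\ge\frac12$ and
$$U(z)=A+2A\log(1+e^{z/2A}).$$
Then $0<U'<1$ and $U''=U'(1-U')/(2A)$. Let $f=U(z)-U(z-1)$. Convexity and Jensen's inequality give
$$U(z)-pf-U(z-p)\le p(1-p)\int_{z-1}^zU''\le\frac{f(1-f)}{2(d-1)}.$$
That is,
$$U(z)-\Psi\big(U(z)-U(z-1)\big)\le U(z-p).\tag{4}$$

We claim that $u_n(m)\le U(m-np)$ for all integers $m$ and all $n\ge d-1$. Let $n=d-1$. For $0\le m\le n$, the bounds $-n\le a_i\le0$ and convexity give
$$u_n(m)\le(1-p)m=A+(1-p)(m-np)\le A+(m-np)_+\le U(m-np).$$
For other $m$ we have $u_n(m)=(m-np)_+$, so the claim holds for $n=d-1$. The function $s-\Psi(s-s')$ is nondecreasing in both variables on the strip $0\le s-s'\le1$. So (3) and (4) prove the claim by induction on $n$.

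Finally, $u_n$ is linear between integers, and $U''\le1/(8A)$. Therefore
$$u_n(np)\le U(0)+\frac1{64A}\le\Big(1+2\log2+\frac1{16}\Big)A<\frac52A.\qquad∎$$

## 4. Pseudoeffective classes

Covers with ordered branch points form a finite étale cover of $M_{0,b}$. Its fibre is the set of tuples $(\tau_1,\dots,\tau_b)$ of transpositions that generate $G$ and have product $1$, modulo conjugation.

This cover is connected. Indeed, the braid group acts transitively on the tuples (Clebsch), and the cube of every standard braid generator fixes $(12),\dots,(12),(23),(23),(34),(34),\dots$. So the pure braid group is also transitive.

Let $X$ be the normalisation of $\overline M_{0,b}$ in this cover. Then $X/S_b$ is birational to $\mathcal H_{d,g}$.

Let $q_e$ be the smoothing parameters of the nodes $e$ of a stable pointed curve. Near a point above that curve, $X$ is the quotient of a Kummer cover $q_e=s_e^N$ by a finite diagonal group. So $X$ is $\mathbb Q$-factorial, and exactly one boundary divisor $\Delta$ through the point lies over $q_e=0$. We write $\widehat\Delta$ for the multiple of $\Delta$ that is locally $\operatorname{div}(q_e)$.

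For $2\le j\le b/2$, let $B_j$ be the pullback to $X$ of the sum of the boundary divisors $D_I$ with $|I|=j$. Let $\kappa$ and $\psi$ be the pullbacks of $K_{\overline M_{0,b}}+\partial$ and $\sum\psi_i$, where $\partial$ is the total boundary. The class $\kappa$ is ample [KM, §3], and
$$\psi=\sum_j\frac{j(b-j)}{b-1}B_j,\qquad\kappa=\psi-\sum_jB_j.\tag{5}$$
Write $B_2=\mathsf N+\mathsf T+\mathsf D$, according to whether the two colliding transpositions are equal, overlap in one letter, or are disjoint. A *$j$-tail* is a component with one node and $j$ marked points.

**Proposition 4.1.** *Let $\eta=10(d-1)/(b-4)$. The class*
$$\mathcal B_V=(1+\eta)\psi-4\mathsf N-\Big(4-\frac{64}{27}x_V\Big)\mathsf T-(4-2y_V)\mathsf D$$
*is pseudoeffective.*

*Proof.* By [BDPP, Theorem 0.2], applied on a resolution, a class is pseudoeffective if it has nonnegative degree on every curve meeting a fixed dense open set. So let $Z\to X$ be a smooth projective curve whose general point satisfies Proposition 3.2. We identify divisor classes with their degrees on $Z$.

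After a finite base change, the Galois closures extend to an admissible $G$-cover $S\to P$ of the family $P\to Z$ of stable pointed curves [ACV]. We may assume that its ramification divisor $R$ is a disjoint union of sections $R_\nu$, with stabilisers $\langle\tau_\nu\rangle$.

The fibres of $S\to Z$ are semistable, so $\omega=\omega_{S/Z}$ is nef by Arakelov's theorem. The sum of the marked sections of $P$ pulls back to $2R$, so
$$\omega\cdot R=-R^2=|G|\psi/4.$$
We compute Chern classes on a resolution of $S$. For a bundle of rank $r$, put
$$\operatorname{disc}=\frac1{|G|}\Big(\frac{c_1^2}{r^2}-\frac{2\operatorname{ch}_2}r\Big).$$
The vector bundle
$$\mathcal E=\ker\Big(V\otimes\mathcal O_S\to\bigoplus_\nu(V/V^{\tau_\nu})\otimes\mathcal O_{R_\nu}\Big)$$
has $\operatorname{ch}\mathcal E=r-rpR+rpR^2/2$. Hence $\operatorname{disc}\mathcal E=p(1-p)\psi/4$.

*Step 1: modification over the 2-tails.* Consider a 2-tail in a fibre of $P$, whose node has local equation $uv=t^\ell$. Its two transpositions generate a dihedral group $K$ of order $2k$, where $k=1,3,2$ for the types $\mathsf N,\mathsf T,\mathsf D$.

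Above the tail lie $|G|/2k$ disjoint copies $Y$ of $\mathbb P^1$. Each meets the rest of the fibre in two nodes, with equation $uv=t^{\ell/k}$. So $\Theta=(\ell/k)Y$ is Cartier, $\Theta\cdot Y=-2$, and $\omega\cdot Y=0$.

Decompose $V$ into irreducible representations $W$ of the stabiliser $K$ of $Y$. Near $Y$ this gives a decomposition $\mathcal E=\bigoplus\mathcal E_W$.

If $\dim W=1$, then $\mathcal E_W|_Y=\mathcal O(-2m)$, where $2m$ counts the points of $R\cap Y$ whose stabiliser acts nontrivially on $W$. Replace $\mathcal E_W$ by $\mathcal E_W(-m\Theta)$.

If $\dim W=2$, then $K=S_3$. In suitable coordinates, $\mathcal E_W|_Y$ consists of the pairs $(f_1,f_2)$ with $f_1(\zeta)=\zeta^2f_2(\zeta)$ whenever $\zeta^6=1$. The pairs $(z^2,1)$ and $(1,z^4)$ have determinant $z^6-1$, so they split this bundle as $\mathcal O(-2)\oplus\mathcal O(-4)$.

This splitting extends to $\Theta$. Indeed, $\Theta$ is a smooth $K$-equivariant deformation of $\mathbb P^1$ over $\mathbb C[t]/t^{\ell/k}$, hence is equivariantly trivial, and $R\cap\Theta$ consists of fixed loci. Replace $\mathcal E_W$ by $\ker(\mathcal E_W\to\mathcal O_\Theta(-4))(-\Theta)$.

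Doing this for every $Y$ gives a vector bundle $\mathcal E'\subset\mathcal E$. Write $\mathcal E|_Y=\bigoplus\mathcal O(-2m_i)$. In both cases the modification changes the Chern character as if the $i$th summand were twisted by $-m_i\Theta$. The change is therefore
$$\sum_i\big(-m_i\Theta+(\ell/k)\,m_i^2\,[\mathrm{pt}]\big).$$
Summing over the $|G|/2k$ curves $Y$, the tail lowers $\operatorname{disc}$ by $\ell$ times the variance of the $r$ numbers $m_i/k$.

These numbers have mean $p$. They equal $0$ or $1$, with two exceptions. For type $\mathsf T$, a proportion $\frac23(1-\chi_3)$ of them equal $\frac13$ or $\frac23$. For type $\mathsf D$, a proportion $\frac12(1-\chi_{22})$ equal $\frac12$. The variances for $\mathsf N,\mathsf T,\mathsf D$ are thus
$$p(1-p),\qquad p(1-p)-\tfrac4{27}(1-\chi_3),\qquad p(1-p)-\tfrac18(1-\chi_{22}).$$
Since $4p(1-p)=1-\chi_2^2$, we obtain
$$\operatorname{disc}\mathcal E'=\tfrac14p(1-p)\,(\mathcal B_V-\eta\psi).\tag{6}$$

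*Step 2: a lower bound.* Put $h=2\omega/(b-4)$. This class is nef, has degree $|G|$ on fibres, and is orthogonal to every $\Theta$.

On the generic fibre, $\mathcal E'=\bigoplus\varphi^*\mathcal O(a_i)$. Let $F_j\subset\mathcal E'$ be the saturation of the first $j$ summands. Put $L_j=c_1(F_j/F_{j-1})$ and $\xi_j=L_j-c_1(\mathcal E')/r$. The quotients are torsion free of rank one, so $2\operatorname{ch}_2\mathcal E'\le\sum L_j^2$.

The class $\xi_j-(a_j+np)h$ has degree zero on fibres. By the Hodge index theorem its square is at most zero. Since $h^2\ge0$, it follows that
$$-r|G|\operatorname{disc}\mathcal E'\le\sum_j\xi_j^2\le2\sum_j(a_j+np)\,\xi_j\cdot h=2\sum_{j<r}(a_j-a_{j+1})\,\Xi_j,\tag{7}$$
where $\Xi_j=(\xi_1+\dots+\xi_j)\cdot h$.

We have $V\otimes\mathcal O(-R-3\sum\Theta)\subset\mathcal E'\subset V\otimes\mathcal O$. Since $h$ is nef, this gives
$$c_1(F_j)\cdot h\le0,\qquad c_1(\mathcal E'/F_j)\cdot h\ge-(r-j)\,R\cdot h.$$
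Together with $c_1(\mathcal E')\cdot h=-rp\,R\cdot h$, these yield
$$\Xi_j\le\min\{pj,\ (1-p)(r-j)\}\,R\cdot h.$$

Let $J(s)=\#\{i:a_i>s\}$. The last sum in (7) is at most $R\cdot h$ times
$$p\int_{-np}^\infty J(s)\,ds+(1-p)\int_{-\infty}^{-np}(r-J(s))\,ds=\sum_i(a_i+np)_+.$$
Now $R\cdot h=|G|\psi/(2b-8)$. Proposition 3.2 and (7) therefore give $\operatorname{disc}\mathcal E'\ge-\frac14p(1-p)\eta\psi$. By (6), $\mathcal B_V\cdot Z\ge0$. ∎

## 5. Extension of pluricanonical forms

An $S_b$-invariant section of $m\kappa$ on $X$ defines a rational $m$-canonical form on $\mathcal H_{d,g}$. Put
$$\mathsf C=2\mathsf N+\tfrac23\mathsf T+\mathsf D+\sum_{j\ge5}\tfrac j5B_j.$$

**Proposition 5.1.** *Let $b\ge480$. If a nonzero invariant section $s$ of $m\kappa$ satisfies $\operatorname{div}s\ge m\mathsf C$, then the corresponding form is regular on every smooth projective model of $\mathcal H_{d,g}$.*

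Write $\frac1m\operatorname{div}s=\sum c_\Delta\widehat\Delta+F$, where $F\ge0$ contains no boundary divisor. We first show that vanishing along $B_3$ and $B_4$ is automatic.

**Lemma 5.2.** *Let $\Delta$ lie over $D_I$, where $j=|I|\in\{3,4\}$. Then $c_\Delta\ge1$. If $j=3$ and the product of the three colliding transpositions is a transposition, then $c_\Delta\ge2$.*

*Proof.* Let $Z_0\subset D_I$ be a general curve obtained by moving one point $i\in I$ on the tail. Then $\kappa\cdot Z_0=j-2$ and $D_I\cdot Z_0=-1$. The other boundary divisors that it meets are the $D_J$ with $J=\{i,i'\}\subset I$ or $J=I\setminus\{i\}$, once each.

Take an irreducible curve $Z\subset\Delta$ above $Z_0$. It is not contained in $F$, so $F\cdot Z\ge0$. This says
$$c_\Delta\ge\sum_J\bar c_J-(j-2).$$
Here $\bar c_J$ is the average, over the sheets of $Z\to Z_0$, of the coefficient of the divisor above $D_J$ that the sheet meets. For $j=3$ we get $c_\Delta\ge3\cdot\frac23-1=1$. For $j=4$ we then get $c_\Delta\ge3\cdot\frac23+1-2=1$.

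Suppose now that $j=3$ and that $\tau_1\tau_2\tau_3$ is a transposition. It suffices to show that each $\bar c_J\ge1$. Either the three transpositions commute, or they generate a copy of $S_3$. In the first case only the types $\mathsf N$ and $\mathsf D$ occur, and we are done.

In the second case, identify the transpositions of $S_3$ with $\mathbb F_3$. There are eight generating triples with the given product, indexed by the nonzero vectors $(\tau_1-\tau_2,\tau_2-\tau_3)\in\mathbb F_3^2$. The two braid generators act as elementary matrices, so their squares generate $\mathrm{SL}_2(\mathbb F_3)$. Thus the pure braid group is transitive on the eight triples.

The sheets of $Z$ form an equivariant quotient of this orbit, and exactly two of the eight triples have $\tau_1=\tau_2$. Hence $\bar c_J\ge\frac14\cdot2+\frac34\cdot\frac23=1$. ∎

*Proof of Proposition 5.1.* We use a logarithmic form of the Reid–Tai argument.

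*Step 1: a formula for the order.* Let $M_0$ be a prime divisor on a smooth projective model $M$, and normalise $M$ in $\mathbb C(X)$. At a general point above $M_0$, the covering is $t=u^N$, where $t$ is a local equation of $M_0$. The stabiliser of that point in $S_b$ is generated by an element $\gamma$ with $\gamma^*u=e^{2\pi i/N}u$.

The rational map to $X$ is defined at this point. Its image determines a stable pointed curve $P_0$, on which $\gamma$ acts. For each node $e$, the parameter $q_e$ pulls back to a unit times $t^{\ell_e}$, with $\ell_e>0$ rational. Let $c_e$ be the coefficient of the corresponding boundary divisor.

Let $\Omega$ be the fibre of $\Omega^1_{\overline M_{0,b}}(\log\partial)$ at $P_0$. Write the eigenvalues of $\gamma^*$ on $\Omega$ as $e^{2\pi i\alpha}$ with $0\le\alpha<1$. The sum of the $\alpha$ is the *age*.

Choose a local frame of logarithmic eigenforms, and express their pullbacks in a logarithmic frame of $(M,M_0)$. The coefficients are eigenfunctions, hence are divisible by $t^\alpha$. Therefore
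$$1+\tfrac1m\operatorname{ord}_{M_0}s\ \ge\ \Phi:=\operatorname{age}+\sum_e\ell_ec_e.\tag{8}$$
If $P_0$ is smooth and $\gamma=1$, then $M$ maps locally to the interior of $X$, and $s$ is regular along $M_0$. We assume $\Phi<1$ and show that this is the only possibility.

*Step 2: estimates for the age.* By the residue sequence, $\Omega$ is a direct sum of one line for each node and one space for each component. The space for a component consists of the quadratic differentials with at most simple poles at its special points. We need three facts.

(a) An orbit of $k\ge2$ summands, each of dimension $w$, contributes at least $w(k-1)/2\ge wk/4$ to the age.

(b) Suppose $\gamma$ preserves a component and acts on it by a rotation $z\mapsto e^{2\pi i\alpha}z$ of order $\nu\ge2$, where $0<\alpha<1$. Suppose there are $k$ free orbits of special points. The differentials then have the basis
$$\frac{z^j\,(dz/z)^2}{\prod_{l=1}^k(z^\nu-\lambda_l)},\qquad1\le j\le k\nu-1,$$
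omitting $j=1$ if $0$ is not special, and $j=k\nu-1$ if $\infty$ is not special. The contribution is $k(\nu-1)/2$, less $\alpha$ for the first omission and $1-\alpha$ for the second. Since the age is below $1$, we get $k(\nu-1)\le3$. So $\nu\le4$, and the component has at most eight special points.

(c) Suppose $\gamma$ preserves both components through $e$, acting with orders $\nu$ and $\nu'$. Comparing eigenvalues on $q_e$ gives $\operatorname{lcm}(\nu,\nu')\,\ell_e\in\mathbb Z$. In particular $\ell_e\ge\frac1{12}$.

*Step 3: the shape of $P_0$.* Let $j_e\le b/2$ be the number of marked points on the smaller side of $e$. By the hypothesis and Lemma 5.2, $c_e\ge\frac23$ always, and $c_e\ge1$ if $j_e\ge3$.

Suppose $j_e\ge b/8\ge60$. If $\gamma$ preserves that side, then $\ell_ec_e\ge j_e/60\ge1$. Otherwise the side and its image share no component, and (a) gives age at least $(j_e-2)/4>1$. Both are impossible, so $j_e<b/8$ for every $e$.

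There is therefore a unique component $P_*$ on the larger side of every node. It is invariant and has more than eight special points. By (b), $\gamma$ fixes it pointwise.

Let $P_1$ be a component meeting $P_*$ at a node $e$. It is invariant. Let $\nu$ be the order of $\gamma$ on it, so that $\ell_e\in\frac1\nu\mathbb Z$. Suppose $j_e\ge3$, so that $c_e\ge1$.

- If $\nu=1$, then $\ell_ec_e\ge1$.
- If $\nu=2$, then either $P_1$ has at least four special points or $\gamma$ swaps two nodes. By (b) or (a), the age is at least $\frac12$. So $\Phi\ge1$.
- If $\nu=4$, the age is at least $\frac34$. So $\Phi\ge1$.
- If $\nu=3$, then (a) and (b) force $P_1$ to be a 3-tail. It contributes at least $\frac13+\ell_ec_e\ge\frac23$ to $\Phi$.

If $j_e=2$, then $P_1$ is a 2-tail, $\ell_e\in\frac12\mathbb Z$, and $\ell_ec_e\ge\frac13$. Type $\mathsf N$ would give $\ell_ec_e\ge1$, and type $\mathsf D$ gives $\ell_ec_e\ge\frac12$.

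If $P_0=P_*$, then $\gamma=1$ and we are done. Otherwise $P_0$ consists of $P_*$ and one of the following:

1. one 2-tail, of type $\mathsf T$ or $\mathsf D$;
2. two 2-tails with $\ell=\frac12$, the first of type $\mathsf T$ and the second of type $\mathsf T$ or $\mathsf D$;
3. one 3-tail, with $\nu=3$, $\ell=\frac13$ and $c<2$.

*Step 4: monodromy excludes these cases.* Use three marked points of $P_*$ to fix a coordinate on the target. A small loop around $M_0$ rotates the cluster of branch points belonging to each tail through the angle $2\pi\ell$. It returns the cover to an isomorphic one. So the resulting braid acts on $(\tau_1,\dots,\tau_b)$ as conjugation by some $\rho\in G$. We list the clusters first in the tuple.

If some transpositions are the edges of a forest on $\{1,\dots,d\}$, the cycles of their product are the components of the forest. Replacing them by their product therefore preserves transitivity.

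*Case 1.* The group generated by $\tau_3,\dots,\tau_b$ contains $\tau_1\tau_2$, so it is transitive and equals $G$. Since $\rho$ centralises it, $\rho=1$. The half twist has an orbit of length $3$ on a pair of type $\mathsf T$, and of length $2$ on a pair of type $\mathsf D$. Hence $\ell\ge\frac32$ or $\ell\ge1$ respectively. Either way $\ell c\ge1$, a contradiction.

*Case 2.* Here $\rho$ centralises the transitive group generated by $\tau_1\tau_2,\ \tau_3\tau_4,\ \tau_5,\dots,\tau_b$. So all cycles of $\rho$ have the same length. Since $\rho$ preserves the supports of the 3-cycle $\tau_1\tau_2$ and of $\tau_5$, that length divides both $3$ and $2$. Thus $\rho=1$. But a half twist does not fix $(\tau_1,\tau_2)$.

*Case 3.* By Lemma 5.2, $\tau_1\tau_2\tau_3$ is not a transposition, so the three edges form a forest. As in Case 1, $\rho=1$. Up to inversion, the braid acts by $(\tau_1,\tau_2,\tau_3)\mapsto(*,\tau_1,\tau_2)$. So $\tau_1=\tau_2=\tau_3$, a contradiction. ∎

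## 6. Proof of Theorem B

Let $d\ge7$ and $g\ge10d^3$, and put $\varepsilon=1/(2d^2)$.

**Lemma 6.1.** *Some rational convex combination $(x,y)$ of the points $(x_V,y_V)$ satisfies $\frac89x\le1-\varepsilon$ and $y\le1-\varepsilon$.*

*Proof.* Let $V$ correspond to the partition $(\lceil d/2\rceil,\lfloor d/2\rfloor)$, and let $k$ be the odd member of $\{d-1,d\}$. The content formula gives $\chi_2=(k-3)/2k$. The restriction of $V$ to $S_3$ contains no sign representation, so $1-3\chi_2+2\chi_3=0$. With (2), this gives
$$x_V=\frac k{k-1},\qquad y_V=1-\frac2{(k-1)(k-2)}.$$
For $d\ge11$ we have $\frac89x_V\le\frac{44}{45}$, and $V$ alone suffices.

The standard representation has $x=\frac{3(d-1)}{4(d-2)}$ and $y=\frac{d-1}{d-2}$. For $7\le d\le10$, give it weight $\beta$ and give $V$ weight $1-\beta$:

| $d$ | $\beta$ | $x$ | $y$ |
|---|---|---|---|
| 7 | 1/5 | 167/150 | 74/75 |
| 8 | 1/5 | 133/120 | 49/50 |
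| 9 | 1/10 | 123/112 | 55/56 |
| 10 | 1/10 | 351/320 | 549/560 |

In each row, $\frac89x$ and $y$ are at most $\frac{97}{98}\le1-\varepsilon$. ∎

By (2), the inequalities $x<\frac98$ and $y<1$ cannot both hold when $d\le6$. This agrees with Theorem A.

Let $\mathcal B$ be the corresponding combination of the classes $\mathcal B_V$. It is pseudoeffective by Proposition 4.1. The bound on $g$ gives
$$\eta+\frac1{b-1}<\frac{5d}g\le\varepsilon.$$
Put $t=\frac1{2(1-\varepsilon)}$ and $\mu=1-t(1+\eta)$. Then $0.48<\mu<t$. We compare the coefficients of $\kappa-t\mathcal B$, computed from (5), with those of $\mathsf C$.

For $j\ge3$, the coefficient of $B_j$ is $\mu\frac{j(b-j)}{b-1}-1$. It is positive for $j=3,4$. It exceeds $j/5$ at $j=5$ and at $j=b/2$, hence also in between by concavity.

For $\mathsf N,\mathsf T,\mathsf D$, set $w=0,\ \frac{64}{27}x,\ 2y$ respectively. The coefficient is
$$1+t(2-w-2\eta)-\frac{2\mu}{b-1}\ >\ 1+t(2-w-2\varepsilon)\ =\ 2-tw.$$
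By Lemma 6.1, $2-tw$ is at least $2$, $\frac23$ and $1$ respectively.

Thus $\kappa-\mathsf C-t\mathcal B$ is a combination of all the boundary divisors with strictly positive coefficients. By (5), it is the sum of an effective class and a small positive multiple of the ample class $\kappa$. Hence $\kappa-\mathsf C$ is big.

A multiple of $\kappa-\mathsf C$, with its natural linearisation, descends to a big line bundle on $X/S_b$. So for sufficiently divisible $m$, the space of invariant sections of $m(\kappa-\mathsf C)$ has dimension at least a positive constant times $m^{b-3}$. By Proposition 5.1, these sections are regular $m$-canonical forms on a smooth projective model of $\mathcal H_{d,g}$. Therefore $\mathcal H_{d,g}$ is of general type. ∎
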